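\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}
\def\cY{\mathcal{Y}}
\def\ocM{\overline{\mathcal{M}}}
\def\rt{\mathrm{rt}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Hodge structures, graph complexes, and $\cM_g$]{Hodge structures, graph complexes, and high-dimensional cohomology of $\cM_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chan, Galatius, and Payne found exponentially many classes of top weight in $H^{4g-6}(\cM_g;\Q)$. We show that such growth is not special to top weight. Let $X$ be a simple Hodge structure of weight greater than $2$ that occurs in the cohomology of a moduli space of stable pointed curves, but not in a tensor product of such cohomology groups of smaller degrees. Then, for some fixed $k$, a Tate twist of $X$ occurs in $H^{4g-6-k}(\cM_g;\Q)$ with multiplicity growing at least exponentially in $g$. The same holds for the Hodge structures generated by canonical forms on any $\ocM_{h,n}$ with $n\geq 1$. The proof grafts cycles of Kontsevich's graph complex onto a homology class of $\ocM_{h,n}$ by an explicit formula, and requires no computation of the cohomology of $\ocM_{h,n}$.
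\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an integer $k$. This paper concerns the groups $H^{4g-6-k}(\cM_g)$ as $g$ grows, or equivalently their Poincar\'e duals $H_c^{2g+k}(\cM_g)$. All stacks are defined over $\mathbb{C}$, and all homology and cohomology is rational.

These groups lie a bounded distance from the virtual cohomological dimension, and Church, Farb, and Putman conjectured that they vanish for large $g$ \cite{CFP}. Chan, Galatius, and Payne \cite{CGP1} disproved this by identifying the weight $0$ part of $H_c^*(\cM_g)$ with the cohomology of Kontsevich's graph complex. Using theorems of Willwacher \cite{Wil15} and Brown \cite{Brown}, they obtained
\begin{equation}\label{eq:cgp}
\dim W_0H_c^{2g}(\cM_g)>\beta^g\qquad\text{for } 0<\beta<\beta_0\text{ and } g\gg0,
\end{equation}
where $\beta_0\approx1.3247$ is the real root of $t^3-t-1$. The recent proof of the Deligne--Drinfeld conjecture by OpenAI, explained in \cite{Wil26}, determines this group completely.

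Weight $0$ involves only the trivial Hodge structure. Moduli spaces of curves carry many others, beginning with those of elliptic, Siegel, and Teichm\"uller modular forms, and there is no classification of them. We ask which ones behave as in \eqref{eq:cgp}. By the multiplicity of a simple Hodge structure in a mixed Hodge structure we mean its multiplicity in the associated weight graded.

\begin{definition}\label{def:new}
Let $X$ be a simple rational Hodge structure of weight $w>0$ that occurs in some $H^w(\ocM_{h,n})$. We call $X$ \emph{new} if it occurs in no tensor product
\[
H^{w_1}(\ocM_{h_1,n_1})\otimes\dots\otimes H^{w_r}(\ocM_{h_r,n_r})
\]
with $r\geq2$ and all $w_i>0$.
\end{definition}

\noindent The only new Hodge structure of weight at most $2$ is $\Q(-1)$, by \cite{AC}. Our main result covers all the others.

\begin{theorem}\label{thm:main}
Let $X$ be a new Hodge structure of weight $w>2$. There are an integer $k<2w$ and a Hodge structure $Y\in\{X,X(-1)\}$ with the following property. For $0<\beta<\beta_0$ and all sufficiently large $g$, the multiplicity of $Y$ in $H_c^{2g+k}(\cM_g)$ is greater than $\beta^g$.
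\end{theorem}

Call a simple Hodge structure \emph{persistent} if it has this property for some $k$.

\begin{corollary}\label{cor:generate}
Every simple Hodge structure that occurs in the cohomology of some $\ocM_{h,n}$ or $\cM_{h,n}$ is a Tate twist of a summand of a tensor product of persistent Hodge structures.
\end{corollary}

\noindent So the groups that were conjectured to vanish contain, up to Tate twist, tensor generators for all Hodge structures in the cohomology of moduli spaces of curves, each with exponentially growing multiplicity.

The classes in Theorem~\ref{thm:main} are explicit. They are obtained by attaching a graph cohomology class to each marked point of a class on $\ocM_{h,n}$. For holomorphic forms no newness hypothesis is needed. Let $\mathsf S_{h,n}\subset H^{3h-3+n}(\ocM_{h,n})$ be the smallest sub-Hodge structure whose complexification contains all canonical forms, that is, all holomorphic forms of top degree.

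\begin{theorem}\label{thm:forms}
Fix $h\geq2$ and $n\geq1$. There are subspaces $U_\ell\subset W_0H_c^{2\ell}(\cM_{\ell,1})$, of codimension bounded by a polynomial in $\ell$, such that gluing gives an injection of Hodge structures
\[
\mathsf S_{h,n}\otimes U_{g_1}\otimes\dots\otimes U_{g_n}\hookrightarrow \Gr^W_{3h-3+n}H_c^{2g+h+2n-3}(\cM_g)
\]
whenever $g_1,\dots,g_n\geq2$ are distinct and $g=h+g_1+\dots+g_n$. In particular, every simple summand of $\mathsf S_{h,n}$ is persistent.
\end{theorem}

\noindent For $h=2$, canonical forms come from vector-valued Siegel cusp forms of degree $2$ and level $1$; see \cite{Petersen,CLPW2}. Genus $1$ is treated in Proposition~\ref{prop:genusone}.

The closest earlier results are those of Payne and Willwacher in weights $2$ and $11$ \cite{PW2,PW11}. In those weights they embed exterior and symmetric powers of graph cohomology in $H_c^*(\cM_g)$, and Theorem~\ref{thm:forms} is modeled on their embeddings. Canning, Larson, Payne, and Willwacher have treated a few further weights and Hodge types \cite{CLPW1,CLPW2}. Each of these arguments starts from a presentation of the relevant part of $H^w(\ocM_{h,n})$ for all $h$ and $n$. Such presentations are known only for small $w$; see the survey \cite{Larson}.

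The obstacle in general is easy to describe. Gluing produces cocycles in the weight spectral sequence, but they might be coboundaries of classes on moduli spaces of larger genus, about which nothing is known. We rule this out by writing down dual cycles whose boundaries never involve a vertex of genus greater than $h$. There are three ingredients.
\begin{enumerate}
\item A substitution on edges turns a graph cycle with a vertex of large valence into a chain whose boundary is a finite difference of high order (Section~\ref{sec:graft}).
\item Differences of high order vanish in a fixed cohomological degree (Section~\ref{sec:differences}).
\item Up to a space of polynomial dimension, the relevant graph homology is represented by cycles with a vertex of large valence (Section~\ref{sec:graphs}).
\end{enumerate}
The substitution in (1) comes from the cyclic symmetry of framed configuration spaces \cite{WilBV}, and an involution of a similar kind appears in \cite{PW11}. The vanishing in (2) is a cohomological relative of the vanishing of modified diagonals \cite{GS}.

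We emphasize what is not proved here. We do not show that tensor products of persistent Hodge structures are persistent, and we give no upper bounds. Our classes account for only a negligible part of the cohomology forced by the Euler characteristic of $\cM_g$ \cite{HZ}, and we do not locate the rest.

\section{Graphs and weights}\label{sec:graphs}

\subsection{The Getzler--Kapranov complex}
For a stable graph $\Gamma$, let $\ocM_\Gamma$ be the product of the moduli spaces of stable curves attached to its vertices. Set
\[
K^d_{g,n}=\bigoplus_\Gamma\big(H_d(\ocM_\Gamma)\otimes\det E(\Gamma)\big)_{\Aut\Gamma},
\]
where $\Gamma$ runs over stable graphs of genus $g$ with $n$ legs. This space is graded by the number of edges. The differential is the alternating sum of all edge contractions, with the decoration in $H_d(\ocM_\Gamma)$ pushed forward along the gluing maps. Deligne's weight spectral sequence \cite{Deligne} gives isomorphisms of Hodge structures
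\begin{equation}\label{eq:gk}
H_e(K^d_{g,n})^\vee\cong\Gr^W_dH_c^{d+e}(\cM_{g,n});
\end{equation}
see \cite{GK,PW2}. We omit $n$ when it is $0$.

We also use two standard facts from \cite{Deligne} about restriction from $\ocM_{h,n}$ to the complement of some boundary divisors. The image of $H^d$ is $W_dH^d$, and the kernel is spanned by Gysin images from the normalizations of the removed divisors.

\subsection{Gluing}\label{sec:gluing}
A class $x\in H^d(\ocM_{h,n})$ is \emph{cuspidal} if its pullback to $\ocM_\Gamma$ vanishes for every graph $\Gamma$ with one edge. Equivalently, $x$ is a cocycle on $K^d_{h,n}$.

Let $x$ be cuspidal, let $\sigma_i$ be a cocycle on $K^0_{g_i,1}$ for $1\le i\le n$, and put $g=h+\sum g_i$. Define a functional $x\circ(\sigma_1,\dots,\sigma_n)$ on $K^d_g$ as follows. Given a decorated graph, consider all ways to choose a vertex of genus $h$ and valence $n$, and to number its half-edges so that the $i$th lies on a bridge cutting off a subgraph $\Gamma_i$ of genus $g_i$. For each choice, evaluate $x$ on that vertex and $\sigma_i$ on $\Gamma_i$, and multiply. The sign is fixed by listing the $n$ bridges first, followed by the edges of $\Gamma_1,\dots,\Gamma_n$. Then sum over the choices.

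The dual differential acts on one vertex at a time, so this functional is a cocycle. Its dependence on $x$ is a morphism of Hodge structures. In the same way, a cocycle on $K^0_{\ell,2}$ can be attached to two of the marked points.

\subsection{Vertices of large valence}
Let $G^{(g,n)}\subset K^0_{g,n}$ be spanned by the graphs with no loops and with all vertices of genus $0$. Graphs with parallel edges vanish in $K^0_{g,n}$, so $G^{(g,n)}$ is a subcomplex. The remaining graphs span a complementary subcomplex, which is acyclic for $g\geq1$ by \cite[Theorem~1.1]{CGP2}.

For a graph in $G^{(g,1)}$, call the vertex carrying the leg the \emph{root}. Let $G^{(g,1)}_{\geq N}$ be spanned by the graphs with at least $N$ edges at the root. Contracting an edge at the root strictly increases this number, so $G^{(g,1)}_{\geq N}$ is a subcomplex.

\begin{proposition}\label{prop:valence}
For fixed $N$, the dimension of the cokernel of
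\[
H_{2g}\big(G^{(g,1)}_{\geq N}\big)\longrightarrow H_{2g}\big(G^{(g,1)}\big)
\]
is bounded by a polynomial in $g$.
\end{proposition}

\begin{proof}
Filter the quotient complex by the number $r<N$ of edges at the root. It suffices to bound $H_{2g}$ of each graded piece. In such a piece only edges away from the root are contracted.

Number the edges at the root and delete the root. This exhibits the graded piece as the $S_r$-coinvariants, twisted by sign and shifted by $r$, of a direct sum of complexes $\bigotimes_i G^{(\ell_i,m_i)}$ with
\[
\sum m_i=r,\qquad \sum(\ell_i+m_i-1)=g.
\]
The number of summands is bounded by a polynomial in $g$. Every stable tree has a vertex with two legs, and these become parallel edges. So the summands with some $\ell_i=0$ vanish in the coinvariants.

For $\ell,m\geq1$, the virtual cohomological dimension of $\cM_{\ell,m}$ is $4\ell-4+m$ \cite{Harer}. By \eqref{eq:gk} and Poincar\'e duality, $H_e(G^{(\ell,m)})=0$ for $e<2\ell-2+m$. Since
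\[
2g=r+\sum(2\ell_i-2+m_i),
\]
only the lowest of the remaining degrees contributes in each factor. The homology in that degree has dimension at most $\dim H^{4\ell-4+m}(\cM_{\ell,m})$.

The fiber of $\cM_{\ell,m}\to\cM_{\ell,1}$ is an iterated fibration of $m-1$ punctured surfaces. Its cohomology vanishes above degree $m-1$, and its cohomology $L$ in that degree has dimension at most $(2\ell+m)^m$. By the Leray spectral sequence and Harer's duality theorem \cite{Harer},
\[
H^{4\ell-4+m}(\cM_{\ell,m})\cong H^{4\ell-3}(\cM_{\ell,1};L)\cong(\mathrm{St}\otimes L)_{\mathrm{Mod}_{\ell,1}},
\]
where $\mathrm{St}$ is the Steinberg module of the mapping class group. Broaddus proved that $\mathrm{St}$ is a cyclic module for all $\ell\geq1$ \cite{Broaddus}. So these coinvariants have dimension at most $\dim L$. As $m<N$, the proposition follows.
\end{proof}

Choose a subspace
\[
U_{g,N}\subset W_0H_c^{2g}(\cM_{g,1})=H_{2g}(G^{(g,1)})^\vee
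\]
complementary to the annihilator of $H_{2g}(G^{(g,1)}_{\geq N})$, and lift it to a space of cocycles. Its codimension is bounded by a polynomial in $g$. Each nonzero element of $U_{g,N}$ pairs nontrivially with a cycle in $G^{(g,1)}_{\geq N}$.

Pullback along the proper map $\pi\colon\cM_{g,1}\to\cM_g$ is injective on $H_c^*$, since $\pi_*(\psi\cdot\pi^*x)=(2g-2)x$. Therefore \eqref{eq:cgp} gives
\begin{equation}\label{eq:U}
\dim U_{g,N}>\beta^g\qquad\text{for fixed $N$, $0<\beta<\beta_0$, and $g\gg0$.}
\end{equation}

\section{Marked points and finite differences}\label{sec:differences}

In this section we fix a genus $h\geq1$, a degree $d$, and a set $\cY$ of simple Hodge structures of weight $d$, none of which is a Tate structure $\Q(-j)$. For a polarizable Hodge structure $H$, write $H_\cY$ for the sum of the isotypic components belonging to $\cY$.

\subsection{Maps of marking sets}
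A map $f\colon S\to T$ of nonempty finite sets gives a map $\ocM_{h,T}\to\ocM_{h,S}$. It forgets $t$ if $f^{-1}(t)$ is empty, relabels $t$ if $f^{-1}(t)$ has one element, and otherwise attaches at $t$ a fixed rational curve marked by $f^{-1}(t)$. Write $f_*$ for the induced map on cohomology and $f^*$ for its transpose on homology. Since the spaces $\ocM_{0,m}$ are connected, these do not depend on choices and are functorial in $f$. This is the structure studied in \cite{CLPW2}.

Let $\cM^\rt_{h,S}\subset\ocM_{h,S}$ be the locus of curves with a smooth component of genus $h$. Let $\cC_{h,S}$ be the stack of smooth curves of genus $h$ with points indexed by $S$, not necessarily distinct. Contracting rational tails gives a proper birational map $\varpi\colon\cM^\rt_{h,S}\to\cC_{h,S}$, compatible with the maps above. Put
\[
P(S)=\big(W_dH^d(\cM^\rt_{h,S})\big)_\cY,\qquad P_0(S)=\varpi^*\big(W_dH^d(\cC_{h,S})\big)_\cY\subset P(S).
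\]
For $A\subset S$ with $|A|\geq2$, let $\Delta_A\subset\ocM_{h,S}$ be the divisor of curves with a rational tail marked by $A$, and let $\delta_A$ be its class.

\begin{lemma}\label{lem:span}
The space $P(S)$ is spanned by $P_0(S)$ and the Gysin images of the spaces $\big(H^{d-2}(\Delta_A)(-1)\big)_\cY$ with $|A|\geq3$.
\end{lemma}

\begin{proof}
The map $\varpi$ is an isomorphism over the locus where no three points coincide. So for $y\in P(S)$, the class $y-\varpi^*\varpi_*y$ vanishes off the divisors $\Delta_A$ with $|A|\geq3$. A lift of this class to $H^d(\ocM_{h,S})_\cY$ is therefore a sum of Gysin images from those divisors and from boundary divisors disjoint from $\cM^\rt_{h,S}$.
\end{proof}

\begin{definition}
A class $b\in H_d(\ocM_{h,S})$ is \emph{admissible} if, as a functional on $H^d(\ocM_{h,S})$, it factors through the surjection
\[
H^d(\ocM_{h,S})\to H^d(\ocM_{h,S})_\cY\to P(S).
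\]
\end{definition}

\noindent The admissible classes form the dual space of $P(S)$, and the maps $f^*$ preserve them.

\subsection{Differences}
Let $Q=\{p_1,\dots,p_n,q\}$. For $f\colon S\to Q$ and $B\subset S$, let $f_B$ agree with $f$ outside $B$ and send $B$ to $q$. For $b\in H_d(\ocM_{h,Q})$ and $A\subset S$, define
\[
D_{f,A}\,b=\sum_{B\subset A}(-1)^{|B|}f_B^*b\ \in H_d(\ocM_{h,S}).
\]
We call this a \emph{difference of $b$ of order $|A|$}.

\begin{proposition}\label{prop:difference}
If $b$ is admissible, then each difference of $b$ of order at least $d$ vanishes on $P_0(S)$.
\end{proposition}

\begin{proof}
Let $S_+=S\sqcup\{*\}$, and extend $f$ by $f(*)=q$. For $a\in A$, let $e_a\colon S_+\to S_+$ send $a$ to $*$ and fix all other elements. These maps are commuting idempotents, and $f_B$ is the restriction to $S$ of $f\circ\prod_{a\in B}e_a$. So it suffices to show that the idempotent
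\[
e=\prod_{a\in A}\big(1-(e_a)_*\big)
\]
kills $(W_dH^d(\cC_{h,S_+}))_\cY$.

The $e_a$ act on the fibration $\cC_{h,S_+}\to\cC_{h,\{*\}}$ and are the identity on its base. On a fiber $C^S$, the map $e_a$ replaces the $a$th coordinate by the base point. Hence $eH^*(C^S)$ lies in degrees at least $|A|\geq d$. By the Leray spectral sequence, restriction to a fiber embeds $eH^d(\cC_{h,S_+})$ in the monodromy invariants of $H^d(C^S)$. These are tensors invariant under the symplectic group, so they form a sum of Tate structures. No element of $\cY$ is a Tate structure.
\end{proof}

We also need some differences to be nonzero. Suppose $h\geq2$, so that $P(\emptyset)$ is defined using $\cM_h$. Write $P(n)$ for $P(\{1,\dots,n\})$, and $\pi_i$ for the map forgetting the $i$th point. A sub-Hodge structure $X\subset H^d(\ocM_{h,n})_\cY$ is \emph{essential} if it injects into
\[
P(n)\Big/\sum_i\pi_i^*P(n-1).
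\]
Let $\iota\colon\{1,\dots,n\}\to Q$ send $i$ to $p_i$, and abbreviate $D=D_{\iota,\{1,\dots,n\}}$.

\begin{lemma}\label{lem:essential}
If $X$ is essential and $x\in X$ is nonzero, then $\langle x,Db\rangle\neq0$ for some admissible $b\in H_d(\ocM_{h,Q})$.
\end{lemma}

\begin{proof}
Otherwise $\sum_B(-1)^{|B|}(\iota_B)_*x$ vanishes in $P(Q)$. Let $\omega_q$ be the pullback of $\psi$ from $\ocM_{h,\{q\}}$. Multiply the relation by $\omega_q$ and push forward along the proper map forgetting $q$.

The term $B=\emptyset$ gives $(2h-2)x$. If $i\in B$, then $\omega_q\cdot(\iota_B)_*x$ is pulled back along the map forgetting $p_i$. So is its pushforward, because $\ocM_{h,Q}$ maps birationally to the fiber product of the two forgetful maps. Thus the image of $x$ lies in $\sum_i\pi_i^*P(n-1)$, a contradiction.
\end{proof}

\section{Grafting graph cycles}\label{sec:graft}

We keep the notation of Section~\ref{sec:differences}, and fix $b\in H_d(\ocM_{h,Q})$.

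\subsection{Graphs attached to a homology class}
Let $I$ be a nonempty finite set, whose elements we call \emph{internal vertices}. Let $\Lambda(I)$ be the exterior algebra on symbols $\theta_{aa'}=\theta_{a'a}$, for distinct $a,a'\in I\sqcup Q$. A product $\mu$ of generators is a graph on $I\sqcup Q$ with ordered edges.

We associate to $\mu$ a decorated graph $[\mu]$. Identify all elements of $Q$ to a single vertex of genus $h$, called the \emph{hub}. Its set $S$ of half-edges comes with a map $f\colon S\to Q$, and we decorate the hub by $f^*b$. Give each internal vertex genus $0$ and the class of a point. Set $[\mu]=0$ if this graph is disconnected or has an internal vertex of valence at most $2$.

If a generator is repeated in $\mu$, then exchanging the two edges is an odd automorphism fixing the decoration, so $[\mu]=0$. Hence $\mu\mapsto[\mu]$ defines a linear map $\Lambda(I)\to\bigoplus_gK^d_g$.

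Suppose $|I|\geq2$. For $j\in I$ and $a\neq j$, define $c_{ja}\colon\Lambda(I)\to\Lambda(I\smallsetminus j)$ by applying the odd derivation $\partial/\partial\theta_{ja}$, followed by the algebra map that sends $\theta_{ja}$ to $0$ and replaces $j$ by $a$ elsewhere. This contracts the edge $ja$. For a monomial $\mu$, put $t_j\mu=c_{ja}\mu$ if $j$ is univalent with neighbor $a$, and $t_j\mu=0$ if $j$ is not univalent.

\begin{lemma}\label{lem:boundary}
If a monomial $\mu$ has no edge with both ends in $Q$, then
\[
\partial[\mu]=\sum_{\{j,a\}}[c_{ja}\mu]-\sum_{j\in I}[t_j\mu],
\]
where the first sum is over unordered pairs with at least one internal vertex.
\end{lemma}

\begin{proof}
If the graph is disconnected, all terms vanish. If it is connected and stable, the $t_j\mu$ vanish and the first sum is the differential. For edges at the hub this is the functoriality of $f^*$.

Suppose some internal vertex has valence at most $2$, so that the left side is $0$. A term on the right can be nonzero only if there is exactly one such vertex $j$ and the contracted edge meets $j$. If $j$ is univalent, this term cancels against $[t_j\mu]$. If $\mu=\theta_{ja}\theta_{ja'}\mu'$ with $j$ bivalent, then $c_{ja}\mu=\theta_{aa'}\mu'=-c_{ja'}\mu$.
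\end{proof}

\subsection{The substitution}
Let $\Gamma$ be a generator of $G^{(\ell,1)}$ with root $u$, and let $p\in Q\smallsetminus q$. Regard the vertices of $\Gamma$ as internal, and define
\begin{equation}\label{eq:z}
z_p(\Gamma)=(\theta_{up}-\theta_{uq})\prod_{ij\in E(\Gamma)}\tau_{ij},\qquad \tau_{ij}=\theta_{ij}-\theta_{iq}-\theta_{jq},
\end{equation}
with the product taken in the order of the edges. For chains $\gamma_i\in G^{(g_i,1)}$ with $g_i\geq2$, we obtain by multilinearity a chain
\[
Z(b;\gamma_1,\dots,\gamma_n)=[z_{p_1}(\gamma_1)\cdots z_{p_n}(\gamma_n)]\in K^d_g,\qquad g=h+\sum g_i.
\]
Different factors use disjoint sets of internal vertices.

\begin{remark}
If $\theta_{ij}$ is read as $d\log(x_i-x_j)$, then $\tau_{ij}$ is its pullback under the inversion $x\mapsto1/(x-x_q)$. This motivates \eqref{eq:z}, but is not used below.
\end{remark}

\begin{proposition}\label{prop:Z}
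Let $N\geq2$, and suppose each $\gamma_i$ is a cycle in $G^{(g_i,1)}_{\geq N}$. Then $\partial Z(b;\gamma_1,\dots,\gamma_n)$ is a linear combination of graphs whose hub has genus $h$ and is decorated by a difference $D_{f,A}\,b$ of order at least $N+n-2$.

Each of these graphs has at most one loop. If there is one, it is at the hub, $f$ sends its two ends to $p_i$ and $q$ for some $i$, neither end is in $A$, and $A$ contains a half-edge sent to $p_i$.
\end{proposition}

\begin{proof}
We compute the terms of Lemma~\ref{lem:boundary} in one factor $z_p(\Gamma)$.

\emph{Edges between internal vertices.} The operator $c_{ji}$ removes the factor $\tau_{ij}$ and turns each $\tau_{jl}$ into $\tau_{il}$. These terms sum to $-z_p(\partial\Gamma)$, so they contribute $0$ for a cycle.

\emph{Edges from $j$ to $q$.} At least two factors $\tau_{jl}$ involve $j$, and the derivation removes at most one. Replacing $j$ by $q$ sends a remaining one to $\theta_{ql}-\theta_{lq}=0$.

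\emph{Univalent vertices.} Each factor involving $j$ has the form $\theta_{ja}-\theta_{jq}$ plus a term not involving $j$. So the part of the product in which $j$ is univalent is a sum of expressions $(\theta_{ja}-\theta_{jq})\mu'$ with $\mu'$ not involving $j$. The operator $t_j$ sends each to $\mu'-\mu'=0$.

\emph{The edge from $u$ to $p$.} The operator $c_{up}$ removes the first factor of \eqref{eq:z} and turns each $\tau_{ul}$ into
\[
(\theta_{lp}-\theta_{lq})-\theta_{pq}.
\]
There are at least $N$ such factors, and $\theta_{pq}^2=0$. So each term of the expansion retains at least $N-1$ factors $\theta_{lp}-\theta_{lq}$. Each of the other $n-1$ graphs supplies one more factor of this form, namely the first factor of \eqref{eq:z}.

Expand all remaining factors into monomials. The two terms of $\theta_{lp}-\theta_{lq}$ give the same graph once $Q$ is collapsed, and differ only in the value of $f$ on one half-edge. Taking $A$ to be the set of these half-edges gives the decoration $D_{f,A}\,b$. The only possible loop is $\theta_{pq}$.
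\end{proof}

\begin{lemma}\label{lem:pairing}
Let $x\in H^d(\ocM_{h,n})$ be cuspidal, and let $g_1,\dots,g_n$ be distinct. If $\sigma_i$ and $\gamma_i$ have degree $2g_i$, then
\[
\big\langle x\circ(\sigma_1,\dots,\sigma_n),\,Z(b;\gamma_1,\dots,\gamma_n)\big\rangle=\langle x,Db\rangle\prod_i\langle\sigma_i,\gamma_i\rangle.
\]
\end{lemma}

\begin{proof}
The hub is the only vertex of positive genus, so only terms in which it has valence $n$ contribute. The first factors in \eqref{eq:z} already give it $n$ edges. Hence each $\tau_{ij}$ must contribute $\theta_{ij}$. What remains is the hub, decorated by $Db$ and joined by bridges to the $\gamma_i$. The bridges can be numbered in only one way, since the $g_i$ are distinct.
\end{proof}

\begin{theorem}\label{thm:graft}
Let $h\geq2$ and $n\geq1$, and suppose $P(S)=P_0(S)$ for all $S$. Let $X\subset H^d(\ocM_{h,n})_\cY$ be an essential sub-Hodge structure consisting of cuspidal classes. If $N\geq\max\{2,d-n+2\}$ and $g_1,\dots,g_n\geq2$ are distinct, then the gluing map
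\[
X\otimes U_{g_1,N}\otimes\dots\otimes U_{g_n,N}\longrightarrow\Gr^W_dH_c^{2g+d+n-2h}(\cM_g),\qquad g=h+\sum g_i,
\]
is injective.
\end{theorem}

\begin{proof}
Let $b$ be admissible, and let $\gamma_i$ be a cycle of degree $2g_i$ in $G^{(g_i,1)}_{\geq N}$. The differences in Proposition~\ref{prop:Z} are admissible and have order at least $d$. They vanish by Proposition~\ref{prop:difference}, since $P=P_0$. So $Z(b;\gamma_1,\dots,\gamma_n)$ is a cycle.

By Lemma~\ref{lem:pairing}, an element of the kernel is killed by every functional $Db\otimes\gamma_1\otimes\dots\otimes\gamma_n$. These span the dual of the source, by Lemma~\ref{lem:essential} and the choice of $U_{g_i,N}$.
\end{proof}

\section{Unmarked curves and curves of genus one}\label{sec:special}

Theorem~\ref{thm:graft} needs a marked point, and it needs $h\geq2$. We now treat the two remaining cases.

\begin{lemma}\label{lem:new}
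Let $X$ be new of weight $w>2$, and let $\Gamma$ be any stable graph.
\begin{enumerate}
\item $X$ is not a Tate structure, and does not occur in $H^{w-2}(\ocM_\Gamma)(-1)$.
\item The isotypic part $H^w(\ocM_{h,n})_X$ injects into $H^w(\cM_{h,n})$.
\item In $H^w(\ocM_\Gamma)$, the structure $X$ occurs only in K\"unneth summands where one factor has degree $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (3) follow from Definition~\ref{def:new}, since $\Q(-1)=H^2(\ocM_{0,4})$. The kernel in (2) is spanned by Gysin images, so it vanishes by (1).
\end{proof}

\subsection{Classes with no marked points}
Here we add two marked points, at the cost of a Tate twist. The chain $Z$ then needs one correction term.

\begin{proposition}\label{prop:closed}
Let $X$ be new of weight $w>2$, let $h\geq2$, and put $F=H^w(\ocM_h)_X$. Suppose that $F$ consists of cuspidal classes, and that the pullback $F\to H^w(\ocM_{h,S})_X$ is an isomorphism for every $S$. Let $N=w+2$. Then for distinct $g_1,g_2\geq2$ there is an injection
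\[
F(-1)\otimes U_{g_1,N}\otimes U_{g_2,N}\hookrightarrow\Gr^W_{w+2}H_c^{2g+w+4-2h}(\cM_g),\qquad g=h+g_1+g_2.
\]
\end{proposition}

\begin{proof}
Take $d=w+2$, $\cY=\{X(-1)\}$, and $n=2$. We identify elements of $F$ with their pullbacks.

\emph{Step 1: the cocycles.} For $x\in F$, the class $x\psi_1\in H^d(\ocM_{h,2})$ is cuspidal. Indeed $\psi_1$ vanishes on $\Delta_{\{1,2\}}$, and every other gluing map to $\ocM_{h,2}$ lies over a gluing map to $\ocM_h$.

We claim that $F\psi_1\cong F(-1)$ is essential. The space $\cM^\rt_{h,2}$ is the fiber square of the universal curve $\pi$. Split $R\pi_*\Q$ as the sum of its shifted cohomology sheaves, and consider the resulting K\"unneth projection
\[
H^d(\cM^\rt_{h,2})\to H^w(\cM_h;R^1\pi_*\Q\otimes R^1\pi_*\Q).
\]
It kills pullbacks from either factor. Modulo such a pullback, $\psi_1$ is the class of the diagonal. So the projection sends $x\psi_1$ to the product of $x|_{\cM_h}$ with the symplectic form, up to sign. That form spans a direct summand of the local system, so the claim follows from Lemma~\ref{lem:new}(2).

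\emph{Step 2: the quotient $P(S)/P_0(S)$.} Let $|S|\geq3$, and consider the gluing map
\[
\xi\colon\ocM_{h,1}\times\ocM_{0,S\sqcup*}\to\ocM_{h,S}.
\]
Pull back along $\xi$ and take the K\"unneth component of bidegree $(w,2)$. By Lemma~\ref{lem:new}(2), this descends to a map
\[
\rho\colon P(S)\to F\otimes H^2(\ocM_{0,S\sqcup*}),
\]
which kills $P_0(S)$. By Lemmas~\ref{lem:span} and~\ref{lem:new}(3), the quotient $P(S)/P_0(S)$ is spanned by the classes $x\delta_A$ with $x\in F$ and $|A|\geq3$. We have
\[
\rho(x\delta_A)=x\otimes\delta_A\quad\text{for }A\neq S,\qquad \rho(x\delta_S)=-x\otimes\psi_*.
\]
The class $\psi_*$ and the $\delta_A$ with $3\leq|A|<|S|$ form a basis of $H^2(\ocM_{0,S\sqcup*})$, by Kapranov's description of this space as an iterated blowup of projective space \cite{Kapranov}. So $\rho$ is surjective with kernel $P_0(S)$.

Dually, regard $F^\vee$ as a summand of $H_w(\ocM_{h,1})$. Then $\xi_*$ is injective on $F^\vee\otimes H_2(\ocM_{0,S\sqcup*})$, and its image consists of the admissible classes vanishing on $P_0(S)$.

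\emph{Step 3: the correction term.} Let $Z=Z(b;\gamma_1,\gamma_2)$, where $b$ is admissible and $\gamma_i$ is a cycle of degree $2g_i$ in $G^{(g_i,1)}_{\geq N}$. By Propositions~\ref{prop:difference} and~\ref{prop:Z}, each hub decoration $D_{f,A}\,b$ in $\partial Z$ equals $\xi_*\lambda$ for a unique $\lambda\in F^\vee\otimes H_2(\ocM_{0,S\sqcup*})$. Replace each hub by a vertex of genus $0$ with a leg $*$, decorated by $\lambda$. This gives a chain
\[
y\in F^\vee\otimes K^2_{g-h,1}.
\]
We claim that $\partial y=0$.

Contraction of edges that are not loops commutes with $\xi_*$. So $\xi_*$ sends that part of $\partial y$ to the part of $\partial\partial Z=0$ in which the hub has genus $h$. It therefore vanishes, by the injectivity in Step~2.

It remains to contract a loop, with ends $a,a'\in S$. We show that the pushforward of $\lambda$ to the resulting moduli space of genus $1$ is zero. The second cohomology of that space is spanned by boundary divisors \cite{AC}. The class of irreducible nodal curves is a multiple of the Hodge class, and pulls back to $0$ in genus $0$. Each other boundary divisor pulls back to some $\delta_{A'}$, where $A'\subsetneq S$ contains both or neither of $a,a'$. So we must show that
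\[
\langle x\otimes\delta_{A'},\lambda\rangle=\langle x\delta_{A'},D_{f,A}\,b\rangle
\]
vanishes for $x\in F$. With the convention $\delta_{\{t\}}=-\psi_t$, the standard pullback formulas \cite{AC} show that this number is
\[
\sum_{B\subset A}(-1)^{|B|}\sum_{T\subset Q,\ f_B^{-1}(T)=A'}\langle x\delta_T,b\rangle.
\]
By Proposition~\ref{prop:Z}, each $f_B$ sends $a,a'$ to $p_i,q$. So each $T$ in the sum contains both or neither of $p_i,q$. Choose $s\in A$ with $f(s)=p_i$. Adding $s$ to $B$, or removing it, does not change $f_B^{-1}(T)$, and the terms cancel in pairs. This proves the claim.

Now regard the factor $F^\vee$ as the decoration of a univalent vertex of genus $h$, and join this vertex to the leg of $y$ by a new first edge. The resulting chain $Z'\in K^d_g$ satisfies $\partial Z'=\xi_*y=\partial Z$. So $Z-Z'$ is a cycle.

The cocycles $x\psi_1\circ(\sigma_1,\sigma_2)$ vanish on $Z'$, which has no bivalent vertex of genus $h$. Injectivity now follows from Lemmas~\ref{lem:essential} and~\ref{lem:pairing}, as in Theorem~\ref{thm:graft}.
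\end{proof}

\subsection{Genus one}
Let $\mathbb V$ be the standard local system on $\cM_{1,1}$. For $w>1$, the Hodge structure
\[
\mathsf E_w=W_wH^1(\cM_{1,1};\operatorname{Sym}^{w-1}\mathbb V)
\]
of cusp forms of weight $w+1$ has types $(w,0)$ and $(0,w)$, and vanishes for $w<11$. It is isomorphic to the part of $H^w(\ocM_{1,w})$ on which $S_w$ acts by the sign character \cite{CF}. Its elements are cuspidal, because boundary divisors have dimension less than $w$.

In genus $1$ translations prevent us from adding the reference point $q$ freely, so one of the $w$ marked points plays that role.

\begin{proposition}\label{prop:genusone}
Let $w\geq11$ and $n=w-1$. For distinct $g_2,\dots,g_n>3$ there is an injection
\[
\mathsf E_w\otimes U_{g_2,3}\otimes\dots\otimes U_{g_n,3}\hookrightarrow\Gr^W_wH_c^{2g+2w-3}(\cM_g),\qquad g=4+g_2+\dots+g_n.
\]
\end{proposition}

\begin{proof}
Take $h=1$ and $d=w$, and let $\cY$ consist of the simple summands of $\mathsf E_w$. Gysin images have no component of type $(w,0)$, so $P=P_0$ by Lemma~\ref{lem:span}. For the same reason, every functional on $\mathsf E_w\subset H^w(\ocM_{1,Q})$ is induced by an admissible class $b$.

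Let $\gamma_1\in G^{(3,1)}_{\geq3}$ be the complete graph on four vertices, with root $u$. It is a cycle, because each contraction has parallel edges. For $i\geq2$, let $\gamma_i$ be a cycle of degree $2g_i$ in $G^{(g_i,1)}_{\geq3}$. Since $3+n-2=w$, Propositions~\ref{prop:difference} and~\ref{prop:Z} show that $Z=Z(b;\gamma_1,\dots,\gamma_n)$ is a cycle.

Let $T\in K^0_{2,2}$ be obtained from the complete graph on four vertices by cutting one edge into two legs. All symmetries of $T$, including those exchanging the legs, act evenly on its five edges. Let $T^\vee$ be the functional with value $1$ on $T$ and $0$ on all other graphs. It is a cocycle because $T$ has the maximal number of edges. For $x\in\mathsf E_w$, let $\phi$ be the cocycle obtained by attaching $T^\vee$ to $p_1$ and $q$, and $\sigma_i\in U_{g_i,3}$ to $p_i$ for $i\geq2$.

Only terms of $Z$ whose hub has valence $w=n+1$ pair with $\phi$. In these, exactly one factor $\tau_{jl}$ contributes an edge $-\theta_{jq}$. This factor must belong to $\gamma_1$, since otherwise a bridge at the hub cuts off a subgraph of genus $3$. Stability forces $l=u$. So there are three choices for $j$, each leaving a copy of $T$. They contribute equally, because rotation about $u$ is an even permutation of the edges of $\gamma_1$.

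A term in which a second half-edge of the hub is sent to $q$ pairs to zero with the cuspidal class $x$. Finally, the two numberings of the legs of $T$ contribute equally: exchanging them transposes two edges, and also changes the sign of $x$. Therefore
\[
\langle\phi,Z\rangle=\pm6\,\langle x,b\rangle\prod_{i\geq2}\langle\sigma_i,\gamma_i\rangle,
\]
with a sign independent of $x$, $b$, $\sigma_i$, and $\gamma_i$. Injectivity follows as before. The degree is $w+7+\sum_{i\geq2}(2g_i+1)=2g+2w-3$.
\end{proof}

\section{Applications}\label{sec:applications}

We now deduce the results stated in the introduction. Each injection constructed above gives persistence in the same way. Fix distinct large values for all but one of the $g_i$, so that the corresponding spaces $U_{g_i,N}$ are nonzero, and let the remaining $g_i$ grow. It differs from $g$ by a constant. Applying \eqref{eq:U} with a number between $\beta$ and $\beta_0$ shows that the multiplicity exceeds $\beta^g$ for all large $g$.

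\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Let $d=3h-3+n$, and let $\cY$ be the set of simple summands of $\mathsf S_{h,n}$. By minimality of $\mathsf S_{h,n}$, each has a nonzero part of type $(d,0)$. So none occurs in a Gysin image, or in $H^d$ of a smooth proper stack of dimension less than $d$.

The first fact gives $P=P_0$, by Lemma~\ref{lem:span}, and shows that $\mathsf S_{h,n}$ injects into $P(n)$. The second shows that $\mathsf S_{h,n}$ is cuspidal and that $P(n-1)=0$. So Theorem~\ref{thm:graft} applies, with $U_\ell=U_{\ell,3h-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h$ be the smallest genus such that $X$ occurs in $H^w(\ocM_{h,S})$ for some $S$. The cohomology in genus $0$ is a sum of Tate structures, so $h\geq1$. Put $F(S)=H^w(\ocM_{h,S})_X$. For $d=w$ and $\cY=\{X\}$, Lemmas~\ref{lem:span} and~\ref{lem:new} give
\[
F(S)\cong P(S)=P_0(S).
\]

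Suppose $h=1$. Then $X$ occurs in $W_wH^w(\cC_{1,S})$ for some $S$. The cohomology of the fibers of $\cC_{1,S}\to\cM_{1,1}$ is a sum of local systems $\operatorname{Sym}^m\mathbb V(-j)$ with $j\geq0$. Since $X$ is not a Tate structure, it occurs in some $\mathsf E_{w-2j}(-j)$. Newness forces $j=0$. By Proposition~\ref{prop:genusone}, $X$ is persistent with $k=2w-3$.

Suppose from now on that $h\geq2$. By Lemma~\ref{lem:new}(3) and minimality of $h$, a class in $F(S)$ pulls back to zero on every boundary divisor other than the $\Delta_A$. Its pullback to $\Delta_A$ is given by $f_*$, where $f\colon S\to S/A$ collapses $A$. In particular $F(\emptyset)$ is cuspidal.

For $S\neq\emptyset$, consider the composition
\[
F(S)\to F(\{*\})\to F(\emptyset),
\]
where the first map is induced by $S\to\{*\}$ and the second is $y\mapsto\pi_*(\psi y)/(2h-2)$. It is a left inverse to pullback and is compatible with all maps $f_*$. Writing $F'(S)$ for its kernel, we get a functorial decomposition $F(S)=F(\emptyset)\oplus F'(S)$.

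If $F'(S)=0$ for all $S$, then $F(\emptyset)\neq0$ and Proposition~\ref{prop:closed} applies. So $X(-1)$ is persistent, with $k=w+4-2h\leq w$.

Otherwise, let $n\geq1$ be minimal with $F'(n)\neq0$. Pullback to each $\Delta_A$ sends $F'(n)$ into $F'(m)=0$ for some $m<n$, so $F'(n)$ is cuspidal. Also $\pi_i^*F(n-1)=F(\emptyset)$ for each $i$, so $F'(n)$ is essential. By Theorem~\ref{thm:graft}, $X$ is persistent with $k=w+n-2h$. Lemma~\ref{lem:essential} provides a nonzero difference of order $n$ of an admissible class, so $n<w$ by Proposition~\ref{prop:difference}. Hence $k<2w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generate}]
By induction on the weight, every simple Hodge structure in $H^*(\ocM_{h,n})$ is a summand of a tensor product of new ones, where the empty product is allowed. Each factor is either $\Q(-1)$ or, by Theorem~\ref{thm:main}, a Tate twist of a persistent Hodge structure. By the weight spectral sequence, each simple Hodge structure in $H^*(\cM_{h,n})$ is a Tate twist of a summand of some $H^*(\ocM_\Gamma)$. The K\"unneth formula completes the proof.
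\end{proof}

\end{document}
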